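\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{exmp}[thm]{Example}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\on}{\operatorname}

\title{Divisors on the moduli space of curves and lengths of closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $a\lambda-\sum b_i\delta_i$ be an effective divisor of slope less than $12$ on $\Mb_g$. We show that there is a hyperbolic surface of genus $g$ on which every simple closed geodesic of type $i$ has length at least $2\pi\sqrt{12b_i/a-1}$. Moreover, the volume of the divisor is bounded by the Weil--Petersson volume of the set of such surfaces. Both statements hold in every genus with no error term, and the volume bound is an equality on an interval of slopes. In particular, the slope of $\Mb_g$ is at least $48\pi^2/(4\pi^2+\on{sys}_g^2)$, where $\on{sys}_g$ is the largest systole in genus $g$. The proof uses an exact property of the Weil--Petersson potential along grafting discs.
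\end{abstract}

\section{Introduction}
A basic problem about $\Mb_g$ is to decide which divisor classes are effective. Harris and Morrison conjectured that every effective divisor has slope at least $6+\frac{12}{g+1}$ \cite{HM}. Farkas and Popa found the first counterexample \cite{FP}. Tseng constructed a large family of virtual counterexamples, all of slope greater than $6+\frac{8}{g+1}$, and viewed this as evidence that the slope of $\Mb_g$ tends to $6$ \cite{T}. Bakker and Grushevsky have since proved that it has order $(\log g)^{-2}$ \cite{BG}. Their upper bound uses Weil--Petersson volumes, and their lower bound uses embedded annuli.

This suggests that the effective cone is governed by hyperbolic geometry. In this note we prove an exact form of one half of that principle, for all genera and all boundary coefficients at once. It has three parts (see Theorem~\ref{main}):
\begin{enumerate}
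\item An effective divisor produces a hyperbolic surface whose simple closed geodesics are long, with explicit bounds read off from its class.
\item A big divisor produces a set of such surfaces whose Weil--Petersson volume is at least the volume of the divisor.
\item The slope of $\Mb_g$ is bounded below by an explicit function of the largest systole in genus $g$.
\end{enumerate}

\subsection{Statement of results}
\subsubsection{Definition of slope}
We work over $\mathbb{C}$, with the stack $\Mb_g$ for $g\geq2$, and put $n=3g-3$. An effective divisor $D=a\lambda-\sum_{i=0}^{\lfloor g/2\rfloor}b_i\delta_i$ with $a,b_i>0$ has slope $a/\min b_i$. The infimum of these slopes is $s(\Mb_g)$. Let $\delta=\sum\delta_i$, and let $\kappa=12\lambda-\delta$, which is ample. Then
\[
D=\frac{a}{12}\Big(\kappa-\sum_i t_i\delta_i\Big),\qquad t_i=\frac{12b_i}{a}-1 .
\]
The slope is less than $12$ exactly when all the $t_i$ are positive. The volume of a rational class is $\on{vol}(D)=\lim n!\,h^0(mD)/m^n$, where $m$ runs over sufficiently divisible integers. It extends continuously to real classes.

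\subsubsection{Definition of the thick parts}
Regard a point $X\in\M_g$ as a hyperbolic surface. A simple closed geodesic has \emph{type $0$} if it is nonseparating, and \emph{type $i$} if it separates $X$ into pieces of genus $i\leq g-i$. For $t=(t_0,\dots,t_{\lfloor g/2\rfloor})$ with all $t_i>0$, define
\[
\Omega_t=\{X\in\M_g:\ \ell_X(\gamma)\geq2\pi\sqrt{t_i}\ \text{ for all $i$ and all $\gamma$ of type $i$}\}.
\]
This set is compact by Mumford's criterion. Let $\mathbb{P}_g$ be the Weil--Petersson probability measure on $\M_g$, and let $\on{sys}_g$ be the maximum over $\M_g$ of the length of a shortest closed geodesic.

\subsubsection{Main results}
\begin{thm}\label{main}
Let $g\geq2$, and let all the $t_i$ be positive.
\begin{enumerate}
\item If $\kappa-\sum t_i\delta_i$ is pseudoeffective, then $\Omega_t$ is nonempty.
\item We have
\[
\on{vol}\Big(\kappa-\sum_i t_i\delta_i\Big)\leq\mathbb{P}_g(\Omega_t)\on{vol}(\kappa).
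\]
Equality holds if the $t_i$ are all equal and at most $(\on{arcsinh}(1)/\pi)^2$.
\item We have
\[
s(\Mb_g)\ \geq\ \frac{48\pi^2}{4\pi^2+\on{sys}_g^2}\ \geq\ \frac{12\pi^2}{\pi^2+\log^2(4g-2)} .
\]
\end{enumerate}
\end{thm}

The surface in Part 1 is a point where the norm of a section is largest, for the metric on $\kappa$ recalled in Section~\ref{background}. The key step is the following description of such points.

Let $\gamma_1,\dots,\gamma_k$ be disjoint simple closed geodesics on $X$. Cut $X$ along them, and cap each boundary circle with a unit disc, glued proportionally to arc length. Identifying the centres of the discs in pairs gives a stable curve $X_0$. Choose coordinates $(q_1,\dots,q_k,z)$ on its deformation space such that the $j$th node persists along $q_j=0$. In a local frame, a section $s$ of $\kappa^{\otimes m}$ has an expansion $\sum_\nu a_\nu(z)q^\nu$. Its \emph{Newton polyhedron} at $X_0$ is
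\[
\on{conv}\{\nu: a_\nu\not\equiv0\}+\mathbb{R}_{\geq0}^k .
\]

\begin{thm}\label{newton}
Let $s$ be a nonzero section of $\kappa^{\otimes m}$ on $\Mb_g$, and suppose that $\|s\|$ attains its maximum at a smooth curve $X$. For any disjoint simple closed geodesics on $X$, of lengths $\ell_1,\dots,\ell_k$, the Newton polyhedron of $s$ at the associated stable curve contains the point
\[
\frac{m}{4\pi^2}\,(\ell_1^2,\dots,\ell_k^2).
\]
\end{thm}

\subsection{Example cases and comparison to literature}
\begin{exmp}
In genus $2$ the largest systole is $2\on{arccosh}(1+\sqrt2)\approx3.057$, attained by the Bolza surface \cite{J}. Part 3 gives $s(\Mb_2)>9.70$. The true value is $10$.
\end{exmp}

\begin{exmp}
Pandharipande proved that $s(\Mb_g)\geq60/(g+4)$ \cite{P}. For $g=24$ and $g=100$ this is about $2.14$ and $0.58$, while Part 3 gives $3.88$ and $2.59$.

The closest earlier result is the bound $s(\Mb_g)\geq c/(\log g)^2$ of \cite[Theorem 1.1]{BG}. It is proved by estimating the curvature of the Hodge bundle along a plumbing disc, and we borrow the idea of testing on such a disc. We plumb along geodesics and use $\kappa$ in place of $\lambda$. With these choices, the estimate is replaced by an identity (Proposition~\ref{potential}).
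\end{exmp}

\begin{exmp}
The canonical class of the stack is $13\lambda-2\delta=\frac{13}{12}(\kappa-\frac{11}{13}\delta)$. Its volume is therefore at most $(13/12)^n\on{vol}(\kappa)$ times the probability that the systole is at least $2\pi\sqrt{11/13}\approx5.78$.

The theorem can also be read as a source of hyperbolic surfaces. For instance, Farkas's divisor of slope $845/132$ on $\Mb_{19}$ \cite{F} yields a surface of genus $19$ with systole greater than $5.87$.
\end{exmp}

\begin{exmp}
For Siegel cusp forms, the method of examining a maximum of the invariant norm is classical. Theorem~\ref{newton} is an analogue of the Semihull Theorem of Poor and Yuen \cite{PY}. There the test discs come from the group acting on Siegel space, and Teichm\"uller space has no such group. Our substitute is suggested by two ideas. One is Mirzakhani's use of $\ell^2/2$ as a moment map \cite{Mi2}. The other is the description of solutions of the homogeneous Monge--Amp\`ere equation by holomorphic discs in a twisted cotangent bundle, due to Semmes and Donaldson (see \cite{Do}).
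\end{exmp}

\subsection{A note on what is not proved}
Theorem~\ref{main} falls short of determining the effective cone or the slope. The converse of Part 1 is false, as genus $2$ shows. For large $g$, Part 3 has the order of magnitude already found in \cite{BG}, and we do not claim that its leading constant is best possible. The new points are the exact inequalities for arbitrary classes, the volume bound, and Theorem~\ref{newton}. The equality case of Part 2 shows that the constant $2\pi$ in the volume bound cannot be increased in any genus.

\section{Discs from grafting}
In this section we prove Theorem~\ref{newton}.

\subsection{The Weil--Petersson form and projective structures}\label{background}
We use three known results. Let $\mathcal{T}$ be Teichm\"uller space, and let $\omega$ be the Weil--Petersson form.

\medskip\noindent\textbf{(A)} In Fenchel--Nielsen coordinates, $\omega=\sum d\ell_j\wedge d\tau_j$, where a full Dehn twist changes $\tau_j$ by $\ell_j$ \cite{W1}. The line bundle $\kappa$ has a continuous hermitian metric $\|\cdot\|$ on $\Mb_g$ which is smooth on $\M_g$ and has Chern form $\omega/2\pi^2$ there \cite{W2}. The integral of $(\omega/2\pi^2)^n$ is $\kappa^n$. Our normalization is that of \cite{Mi2}.

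\medskip
Let $\mathcal{P}\to\mathcal{T}$ be the space of marked complex projective structures. Two structures on the same Riemann surface differ by a Schwarzian derivative, which is a holomorphic quadratic differential. So $\mathcal{P}$ is a holomorphic affine bundle modelled on $T^*\mathcal{T}$. Uniformization gives a smooth section $\sigma_F$, equivariant for the mapping class group.

\medskip\noindent\textbf{(B)} There is a constant $c\neq0$ such that, for every local holomorphic section $\sigma$ of $\mathcal{P}$, the $(1,0)$-form $\sigma_F-\sigma$ satisfies $\bar\partial(\sigma_F-\sigma)=c\,\omega$ \cite{ZT,Mc2}.

\medskip
Let $\gamma_1,\dots,\gamma_k$ be disjoint simple closed geodesics on $X$, of lengths $\ell_j$, and let $u_j>0$ be weights. For $\zeta=x+iy$ with $y\geq0$, twist along each $\gamma_j$ by $u_jx$. Then insert along $\gamma_j$ the flat cylinder
\[
A_j=\{0\leq\on{Im}w\leq u_jy\}/(w\sim w+\ell_j).
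\]
The resulting surface carries the \emph{grafted} projective structure $E(\zeta)$. It agrees with the hyperbolic structure outside the cylinders and has the chart $e^w$ on each $A_j$.

\medskip\noindent\textbf{(C)} With the appropriate direction of twisting, $\zeta\mapsto E(\zeta)\in\mathcal{P}$ is holomorphic and extends holomorphically across the real axis \cite[Section 2]{Mc1}. Indeed, its holonomy is the bending deformation, which is entire in $\zeta$, and the holonomy map is a local biholomorphism (see also \cite{Du}). For real $\zeta$, the structure $E(\zeta)$ is Fuchsian.

\subsection{Definition of the discs}
Fix positive integers $p_1,\dots,p_k$. Take $u_j=p_j\ell_j$, and put
\[
\Lambda=\sum_j p_j\ell_j^2 .
\]
Let $F(\zeta)\in\mathcal{T}$ be the Riemann surface underlying $E(\zeta)$. Replacing $\zeta$ by $\zeta+1$ changes only the marking, by $p_j$ Dehn twists about each $\gamma_j$. Hence $F$ descends to a family over $0<|q|\leq1$, where $q=e^{2\pi i\zeta}$.

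The cylinder $A_j$ has circumference $\ell_j$ and height $p_j\ell_jy$. So this family is obtained from $X_0$ by the plumbing $z_jz_j'=q^{p_j}$, where $z_j,z_j'$ are the coordinates on the two caps at $\gamma_j$. It therefore extends to a map
\[
f:\{|q|\leq1\}\longrightarrow\Mb_g,
\]
holomorphic near the closed disc, with
\begin{equation}\label{contact}
f(1)=X,\qquad f(0)=X_0,\qquad\on{ord}_0f^*q_j=p_j .
\end{equation}
We call $f$ a \emph{grafting disc}.

\subsection{The potential on a grafting disc}
The difference $\sigma_F(F(\zeta))-E(\zeta)$ is a cotangent vector at $F(\zeta)$. Define
\[
\vartheta(\zeta)=\big\langle\sigma_F(F(\zeta))-E(\zeta),\,F'(\zeta)\big\rangle .
\]

\begin{lem}\label{theta}
The function $\vartheta$ has period $1$, vanishes on the real axis, and satisfies $\bar\partial(\vartheta\,d\zeta)=c\,F^*\omega$. As $y\to\infty$, it converges uniformly in $x$ to $c_1\Lambda$, where $c_1$ is a universal constant.
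\end{lem}

\begin{proof}
Periodicity follows from the equivariance of $\sigma_F$, and the vanishing follows from (C). For a local holomorphic section $\sigma$ of $\mathcal{P}$, we have
\[
\vartheta\,d\zeta=F^*(\sigma_F-\sigma)+\langle\sigma\circ F-E,F'\rangle\,d\zeta .
\]
The last term is holomorphic by (C), so (B) gives the differential equation.

To find the limit, write $\sigma_F(F(\zeta))-E(\zeta)=\phi_j(w)\,dw^2$ on $A_j$. Varying $\zeta$ reglues $A_j$ along its middle circle by a translation. The Kodaira--Spencer class $F'(\zeta)$ is thus represented by the vector fields $p_j\ell_j\,\partial/\partial w$ near these circles. By Serre duality,
\[
\vartheta(\zeta)=c_2\sum_jp_j\ell_j\int_0^{\ell_j}\phi_j\Big(v+\frac{i\,p_j\ell_jy}{2}\Big)\,dv
\]
for a universal constant $c_2$.

Let $G_j$ be a lift of the inclusion $A_j\subset F(\zeta)$ to universal covers, mapping a strip to the upper half-plane. It is a chart for the Fuchsian structure of $F(\zeta)$. The Schwarzian derivative of $e^w$ is $-\frac12$, so
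\[
\phi_j=S(G_j)+\tfrac12 .
\]
The map $G_j$ is injective, because $A_j$ is embedded and $\pi_1$-injective. By the Kraus--Nehari inequality, a univalent function on a disc of radius $R$ has Schwarzian at most $6/R^2$ in absolute value at the centre. Hence $|S(G_j)|\leq24/(p_j\ell_jy)^2$ on the middle circle, and $\vartheta\to c_2\Lambda/2$.
\end{proof}

Choose a holomorphic frame $e$ of $f^*\kappa$, smooth up to the boundary, with $\|e\|=1$ on $|q|=1$. To obtain one, start with any frame $e_0$ and multiply by $\exp(h_0)$, where $h_0$ is holomorphic and $\on{Re}h_0=-\log\|e_0\|$ on the circle. Put
\[
\rho=-\log\|e\|^2 .
\]
By (A), the function $\rho$ is continuous on the closed disc. Away from $0$ it is smooth and satisfies $\pi i\,\partial\bar\partial\rho=f^*\omega$. There is no reason for $\rho$ to be rotationally symmetric. Nevertheless, its normal derivative on the boundary is constant.

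\begin{prop}\label{potential}
With $r=|q|$, we have $\dfrac{\partial\rho}{\partial r}=\dfrac{\Lambda}{2\pi^2}$ at every point of the unit circle.
\end{prop}

\begin{proof}
We first show that the derivative equals $C\Lambda$, for a constant $C$ depending at most on $g$. View $\rho$ as a periodic function of $\zeta$. By Lemma~\ref{theta}, the function
\[
H=\frac{\partial\rho}{\partial\zeta}+\frac{\vartheta}{c\pi i}
\]
is holomorphic and periodic on the upper half-plane, and continuous up to the real axis. Let $\chi$ be a smooth radial function of integral $1$, supported in the unit disc. For $y>1$, the mean value property gives
\[
H=H*\chi=\rho*\frac{\partial\chi}{\partial\zeta}+\frac{\vartheta*\chi}{c\pi i}.
\]
As $y\to\infty$, the function $\rho$ tends uniformly to a constant, so the first term tends to $0$. The second tends to $c_1\Lambda/(c\pi i)$. Thus $H$ extends holomorphically over $q=0$ with this value.

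On the real axis, both $\rho$ and $\vartheta$ vanish. There $H=-\frac i2\,\partial\rho/\partial y$, which is purely imaginary. A holomorphic function on the disc with imaginary boundary values is constant. This proves that $\partial\rho/\partial r=C\Lambda$ on the circle.

It remains to find $C$. The circular means of $\rho$ are bounded and convex as functions of $\log r$, so their derivative in $\log r$ tends to $0$ as $r\to0$. Green's formula then gives
\begin{equation}\label{area}
\frac1{2\pi^2}\int_{0<|q|\leq1}f^*\omega=\frac1{4\pi}\int_{|q|=1}\frac{\partial\rho}{\partial r}\,d\theta=\frac{C\Lambda}2 .
\end{equation}
In particular $C\geq0$.

Now take $k=1$ and $p_1=1$. Choose Fenchel--Nielsen coordinates containing $\gamma_1$, and let its length $\ell$ run from $1$ to $2$ with the other coordinates fixed. The cut surfaces and their boundary parametrizations vary continuously, and hence so do the grafting discs. Their boundary circles sweep out the annulus
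\[
\{1\leq\ell\leq2,\ \tau\in\mathbb{R}/\ell\mathbb{Z}\},
\]
whose $\omega$-area is $3/2$ by (A). This annulus and the two end discs form a null-homotopic sphere in $\Mb_g$, so $\kappa$ has degree $0$ on it.

We compute this degree by integrating curvature. Smoothing the metric near the centres of the two discs does not change the boundary integral in \eqref{area}. We obtain
\[
\frac{C\,(2^2-1^2)}2=\frac{3/2}{2\pi^2},
\]
so $C=1/2\pi^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{newton}}
\begin{proof}
Fix positive integers $p=(p_1,\dots,p_k)$, and let $f$ be the corresponding grafting disc through $X$. Write $f^*s=h\,e^m$, and let $N=\on{ord}_0h$. On the unit circle,
\[
|h|=\|f^*s\|\leq\|s(X)\|=|h(1)| .
\]
The maximum principle applied to $h/q^N$ gives $|h(r)|\leq r^N|h(1)|$ for $0<r<1$. Therefore
\[
\frac{\partial}{\partial r}\log|h|^2\,\Big|_{q=1}\geq2N .
\]
On the other hand, $X$ is a critical point of $\log\|s\|^2$, and this function pulls back to $\log|h|^2-m\rho$. By Proposition~\ref{potential}, the derivative above equals $m\Lambda/2\pi^2$. Combining this with \eqref{contact}, we get
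\[
\min_{a_\nu\not\equiv0}\langle p,\nu\rangle\ \leq\ N\ \leq\ \frac m{4\pi^2}\sum_jp_j\ell_j^2 .
\]
The outer inequality holds for every positive integer vector $p$. The Newton polyhedron has finitely many vertices, so by scaling and continuity it holds for every $p\in\mathbb{R}_{\geq0}^k$. These inequalities say exactly that $\frac m{4\pi^2}(\ell_j^2)_j$ lies in the polyhedron.
\end{proof}

\section{Application to slopes of $\Mb_g$}
\subsection{Setup}
Suppose for now that the $t_i$ are positive and rational. For sufficiently divisible $m$, put
\[
V_m=H^0\Big(\Mb_g,\ m\kappa-\sum_i mt_i\delta_i\Big)\subset H^0(\Mb_g,\kappa^{\otimes m}).
\]

\begin{lem}\label{maximum}
If $s\in V_m$ is nonzero, then every maximum point of $\|s\|$ lies in $\Omega_t$.
\end{lem}

\begin{proof}
The function $\|s\|$ is continuous on $\Mb_g$ and vanishes on the boundary, so any maximum point $X$ is a smooth curve. Let $\gamma$ be a simple closed geodesic of type $i$ on $X$. Apply Theorem~\ref{newton} with $k=1$. Every exponent in the expansion of $s$ is at least $mt_i$, so $m\,\ell_X(\gamma)^2/4\pi^2\geq mt_i$.
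\end{proof}

\subsection{Proof of Theorem~\ref{main}}
\begin{proof}[Proof of Part 1]
Let $t'$ be rational with $0<t_i'<t_i$ for all $i$. For small $\epsilon>0$, the class $\kappa-\sum t_i'\delta_i$ is the sum of $\epsilon\kappa$, the pseudoeffective class $(1-\epsilon)(\kappa-\sum t_i\delta_i)$, and an effective boundary class. It is therefore big, and $\Omega_{t'}$ is nonempty by Lemma~\ref{maximum}. As $t'$ increases to $t$, these compact sets decrease to $\Omega_t$. So $\Omega_t$ is nonempty.
\end{proof}

\begin{proof}[Proof of Part 2]
By the same limiting argument, we may assume that $t$ is rational. We may also assume that $\Omega_t$ is nonempty, since otherwise every $V_m$ is zero. We combine Lemma~\ref{maximum} with the standard local estimate for Bergman functions, as in \cite{Be}.

Work on the coarse moduli space, with the measure $d\mu=(\omega/2\pi^2)^n/n!$. Its total mass is $\on{vol}(\kappa)/n!$. Let $U$ be an open neighbourhood of $\Omega_t$ that is relatively compact in the locus of smooth curves. Give $V_m$ the inner product with squared norm $\int_U\|s\|^2d\mu$. For an orthonormal basis $(s_\alpha)$, put
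\[
B_m(X)=\sum_\alpha\|s_\alpha(X)\|^2=\sup_{0\neq s\in V_m}\frac{\|s(X)\|^2}{\int_U\|s\|^2d\mu}.
\]
Then $\dim V_m=\int_UB_m\,d\mu$.

Let $X\in U$. Near $X$ in $\mathcal{T}$, choose coordinates $z$ and a frame of $\kappa$ whose squared norm is $\exp(-\pi|z|^2+O(|z|^3))$. Then $d\mu$ is $1+O(|z|)$ times Lebesgue measure. The sub-mean value inequality on spheres, together with $\int_{\mathbb{C}^n}e^{-m\pi|z|^2}=m^{-n}$, gives
\begin{equation}\label{mean}
\|s(X)\|^2\leq(1+o(1))\,m^n\int_{|z|\leq m^{-2/5}}\|s\|^2d\mu .
\end{equation}
The error is independent of $s$, and is uniform for $X$ in a compact subset of $U$.

We draw two conclusions. First, for almost every $X\in U$, the ball in \eqref{mean} embeds in $U$ when $m$ is large. Hence
\[
\limsup_m m^{-n}B_m(X)\leq1\qquad\text{for almost every }X\in U .
\]
Second, for large $m$ and all $X\in\Omega_t$, the ball maps to $U$ with uniformly bounded multiplicity. Hence $B_m\leq C'm^n$ on $\Omega_t$, with $C'$ independent of $m$. By Lemma~\ref{maximum}, the same bound holds on all of $U$.

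The reverse Fatou lemma now gives $\limsup m^{-n}\dim V_m\leq\mu(U)$. Letting $U$ shrink to $\Omega_t$ proves the inequality. The equality case is treated in Appendix~\ref{equality}.
\end{proof}

\begin{proof}[Proof of Part 3]
Both bounds are less than $12$, so it is enough to consider an effective divisor of slope $s<12$. Then $s\lambda-\delta$ is $\mathbb{Q}$-effective. Apply Part 1 with all $t_i=12/s-1$. A shortest closed geodesic on a closed hyperbolic surface is simple, so
\[
\on{sys}_g\geq2\pi\sqrt{12/s-1}.
\]
This is the first inequality.

A surface with systole $\ell$ contains an embedded open disc of radius $\ell/2$. Comparing areas gives $2\pi(\cosh(\ell/2)-1)\leq4\pi(g-1)$. Hence $\on{sys}_g\leq2\log(4g-2)$, which gives the second inequality.
\end{proof}

\appendix
\section{The equality case}\label{equality}
\begin{proof}[Proof of Part 2 of Theorem~\ref{main}, continued]
Suppose that all the $t_i$ equal a number $t$, and that $L=2\pi\sqrt t\leq2\on{arcsinh}(1)$. Then $t<1/11$, so $\kappa-t\delta$ is ample by \cite{CH}. It therefore suffices to show that
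\begin{equation}\label{goal}
\int_{\Mb_g}\exp\Big(2\pi^2\kappa-\frac{L^2}2\delta\Big)=\int_{\Omega_t}\frac{\omega^n}{n!},
\end{equation}
where all integrals are now taken over stacks.

For a stable graph $\Gamma$, let $\xi_\Gamma:\prod_v\Mb_{g_v,n_v}\to\Mb_g$ be the gluing map. The boundary has normal crossings, and the branch given by an edge $e$ has normal class $-\psi_e-\psi_e'$. Apply the identity
\[
e^{-L^2D/2}=1-D\int_0^Le^{-\ell^2D/2}\,\ell\,d\ell
\]
to each branch $D$. This gives
\[
e^{-L^2\delta/2}=\sum_\Gamma\frac{(-1)^{|E(\Gamma)|}}{|\on{Aut}\Gamma|}\ \xi_{\Gamma*}\prod_{e\in E(\Gamma)}\int_0^Le^{\ell_e^2(\psi_e+\psi_e')/2}\,\ell_e\,d\ell_e .
\]
The class $\kappa$ pulls back to the sum of the classes $\kappa_1$ of the factors. By \cite{Mi2}, the integral of $\exp(2\pi^2\kappa_1+\frac12\sum\ell_j^2\psi_j)$ over $\Mb_{h,k}$ is the Weil--Petersson volume $V_{h,k}(\ell)$ of the space of surfaces with boundary lengths $\ell_j$. So the left side of \eqref{goal} equals
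\[
\sum_\Gamma\frac{(-1)^{|E(\Gamma)|}}{|\on{Aut}\Gamma|}\int_{[0,L]^{E(\Gamma)}}\prod_vV_{g_v,n_v}(\ell)\prod_e\ell_e\,d\ell_e .
\]
By Mirzakhani's integration formula \cite{Mi1}, this is the integral over $\M_g$ of $\sum_S(-1)^{|S|}$. Here $S$ runs over the sets of disjoint simple closed geodesics of length less than $L$, including the empty set.

By the collar lemma, any two simple closed geodesics of length less than $L$ are disjoint. The sum is therefore $1$ on $\Omega_t$ and $0$ elsewhere, which proves \eqref{goal}.
\end{proof}

\end{document}
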